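\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\na{\nabla}\def\pa{\partial}\def\De{\Delta}\def\la{\lambda}\def\al{\alpha}
\def\ls{\lesssim}\def\lx{\lessapprox}\def\ve{\varepsilon}\def\tg{\tilde\gamma}
\def\R{\mathbb R}\def\T{\mathbb T}
\def\cN{\mathcal N}\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cR{\mathcal R}
\def\cT{\mathcal T}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cE{\mathcal E}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\dv{\operatorname{div}}\def\curl{\operatorname{curl}}

\begin{document}
\title[Large streaks with no-slip boundary condition]{Asymptotic stability of large streaks and the threshold of 3-D monotone shear flows with no-slip boundary condition}
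\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a three-dimensional channel, streamwise rolls of size $K\nu$ deform a shear flow by an amount of order one. We prove that, for any $K$, the resulting streak is asymptotically stable between no-slip walls if its profile never has a critical point or an inviscid Rayleigh mode. The streamwise-dependent perturbation may have size $\nu^{99/100}$ in $H^4$. As a consequence, strictly convex or concave monotone shear flows have transition threshold at most $1$ in the 3-D no-slip channel. The proof rests on a resolvent estimate for parallel flows $U(y,z)$ that need not be close to any planar flow, and on the fact that the viscous wall layer has no unstable mode, however much the wall shear varies in the spanwise direction.
\end{abstract}
\maketitle

\section{Introduction}

Many wall-bounded shear flows become turbulent although they are linearly stable. We study this phenomenon for the Navier--Stokes equations
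\begin{equation}\label{NS}
\pa_tv+v\cdot\na v-\nu\De v+\na p=0,\qquad \dv v=0,\qquad v|_{y=0}=0,\quad v|_{y=1}=e_1 .
\end{equation}
Here $(y,z)\in\Sigma=(0,1)\times\T$, and $(v,p)$ has period $2\pi/k_0$ in $x$ for a fixed $k_0\ge1$. The transition threshold problem \cite{TTRD,BGM} asks for the smallest $\beta$ such that perturbations of size $o(\nu^\beta)$ in a given norm cannot destroy the laminar flow. The results closest to ours are the following.

For the 3-D Couette flow,
\begin{itemize}
\item on $\T\times\R\times\T$, $\beta\le1$ in Gevrey classes \cite{BGM1} and in $H^2$ \cite{WZ}, and somewhat larger Gevrey perturbations are controlled while the streak they create stays small \cite{BGM2};
\item in the no-slip channel, $\beta\le1$ in $H^2$, by the memoir of Chen, Wei and Zhang \cite{CWZ};
\item in the same channel, steady states at $L^2$ distance $O(\nu^{1/2})$ are reported in \cite{BGIY}.
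\end{itemize}

For the 2-D no-slip channel,
\begin{itemize}
\item $\beta\le\frac12$ for the Couette flow \cite{CLWZ};
\item $\beta\le\frac12$ for convex or concave monotone flows, by Li, Shen and Zhang \cite{LSZ}. For the linear theory, see \cite{AH,CWZ2}.
\end{itemize}

These works leave two questions open. The first is whether monotone flows other than the Couette flow have threshold $1$ in the physical, three-dimensional channel. The second is what happens \emph{at} the threshold. The smallness of the constant in the condition $\|v^{\rm in}-ye_1\|_{H^2}\le c\nu$ of \cite{CWZ} keeps the flow close to Couette for all time, whereas data of size $K\nu$ change it by order one. The accepted physical picture \cite{Wal,RSBH,Cha} is that transition then requires an inviscid instability of the deformed profile. We prove a theorem of this kind, and it answers the first question as well.

Write $\bar v$ for the average in $x$, $v_{\ne}=v-\bar v$ and $v_\perp=(v_2,v_3)$. A \emph{streak} is a solution $(U,\nu V)(\nu t,y,z)$ of \eqref{NS}. In the slow time $\tau=\nu t$ it solves a system that does not contain $\nu$:
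\begin{equation}\label{streak}
\left\{\begin{aligned}
&\pa_\tau V+V\cdot\na V+\na\pi=\De V,\quad \dv V=0,\quad V|_{\pa\Sigma}=0,\\
&\pa_\tau U+V\cdot\na U=\De U,\quad U|_{y=0}=0,\quad U|_{y=1}=1 .
\end{aligned}\right.
\end{equation}

\begin{definition}\label{def}
Let $U\in C^3(\overline\Sigma)\cap C^\infty(\Sigma)$ have the wall values $0$ and $1$. A \emph{Rayleigh mode} is a nonzero $q\in H^2(\Sigma)$ such that
\begin{equation}\label{Ray}
(U-c)\De_kq=2\na U\cdot\na q,\qquad \pa_yq|_{\pa\Sigma}=0,\qquad \De_k=\pa_y^2+\pa_z^2-k^2,
\end{equation}
for some $k\in\{k_0,2k_0,\dots\}$, where either $\im c>0$, or $c\in(0,1)$ and
\begin{equation}\label{out}
\lim_{t\to+\infty}t^2\int_\Sigma e^{-itU}\chi\,\De_kq=0\qquad\text{for all }\chi\in C_c^\infty(\Sigma).
\end{equation}
We call $U$ \emph{stable} if $\na U\neq0$ on $\overline\Sigma$ and $U$ has no Rayleigh mode.
\end{definition}

Equation \eqref{Ray} is the pressure form of the linearized Euler equations \cite{HH}, and \eqref{out} is the usual rule for crossing the critical layer. When $U=U(y)$, a Rayleigh mode gives an eigenvalue or an embedded eigenvalue of the Rayleigh operator (Lemma \ref{planar}).

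Our main result reads as follows.

\begin{theorem}\label{main}
Let $U^{\rm in}\in C^\infty(\overline\Sigma)$ have the wall values $0,1$ and satisfy $\De U^{\rm in}|_{\pa\Sigma}=0$. Let $V^{\rm in}\in H^3\cap H^1_0(\Sigma)$ be divergence free. Assume that the solution of \eqref{streak} with these data has a stable profile $U(\tau)$ for every $\tau\ge0$. Then for each $\sigma>0$ there are $\nu_0,\delta,\epsilon,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $v^{\rm in}$ be divergence free, satisfy the boundary conditions, and obey
\[
\|v^{\rm in}-U^{\rm in}e_1\|_{H^4}\le\nu^{\frac{99}{100}},\qquad \|\nu^{-1}\bar v^{\rm in}_\perp-V^{\rm in}\|_{H^3}\le\delta .
\]
Then the strong solution of \eqref{NS} is global and converges to $ye_1$ in $L^2$. If $(U^s,V^s)$ solves \eqref{streak} with data $(U^{\rm in},\nu^{-1}\bar v_\perp^{\rm in})$, then
\begin{gather*}
\big\|e^{\epsilon\nu^{1/3}t}(v_{\ne},\,\pa_xv,\,\nu^{\frac13}\na v_{\ne})\big\|_{L^\infty L^2}+\big\|e^{\epsilon\nu^{1/3}t}\,\na U^s(\nu t)\cdot v_{\ne}\big\|_{L^2L^2}\le C\nu^{-\sigma}\|v_{\ne}^{\rm in}\|_{H^4},\\
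\|\bar v_1-U^s(\nu t)\|_{L^\infty H^1}+\|\nu^{-1}\bar v_\perp-V^s(\nu t)\|_{L^\infty L^2}\le\nu^{\frac25}.
\end{gather*}
\end{theorem}

\begin{corollary}\label{cor}
Let $U^{\rm in}(y)$ be smooth, with wall values $0,1$, with $\pa_yU^{\rm in}>0$ on $[0,1]$, and with $\pa_y^2U^{\rm in}=0$ at $y=0,1$. Suppose that $\pa_y^2U^{\rm in}$ has no zero in $(0,1)$, or vanishes identically. Then the conclusions of Theorem \ref{main} hold whenever $\|v^{\rm in}-U^{\rm in}e_1\|_{H^4}\le c\nu$, with $c>0$ independent of $\nu$.
\end{corollary}

Several remarks are in order.
\begin{itemize}
\item Neither $V^{\rm in}$ nor $U^{\rm in}-y$ is assumed small, and the level curves of $U$ may overturn. For $U^{\rm in}=y$, the theorem says that data $ye_1+\nu u^{\rm in}$, with $u^{\rm in}\in H^4$ fixed and of any size, return to laminar flow for all small $\nu$ unless the streak develops a critical point or a Rayleigh mode.
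\item The hypothesis is purely inviscid. This is not to be expected a priori, since no-slip walls can destabilize flows that are stable for the Euler equations.
\item The absence of Rayleigh modes is used only for $k$ below a constant that depends on the streak and on $\sigma$. Thus, for a short enough streamwise period, the theorem applies to every streak without critical points.
\item We do not prove a converse, and we do not treat profiles with critical points. For small perturbations of the Couette flow, \cite{CWZ} needs less regularity and has no loss $\nu^{-\sigma}$.
\end{itemize}

\medskip
\noindent\textbf{Difficulties and key ingredients.}
\begin{enumerate}
\item \emph{Curved critical layers.} We use the unknown $w=\na U\cdot u$ and the derivative $\na^\perp U\cdot\na$, which come from \cite{WZ,CWZ}. As observed there, the equation for $w$ contains a singular viscous commutator. For a large streak it has no small coefficient. We test the equation with explicit Airy profiles and show that the commutator is compact and disappears in the limit. This permits a limiting absorption argument by contradiction, in the spirit of \cite{WZZ,CWZ2}.
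\item \emph{The wall layer.} The splitting into a Dirichlet solution and Airy correctors \cite{CLWZ} is applied to test functions, and only at the viscous scale. When the critical layer meets a wall, the wall pressure solves the zero-displacement case of the equation of Smith--Walton and Hall--Smith \cite{SW,HS}. We show that it has only the zero solution for \emph{every} positive wall shear (Lemma \ref{nowall}). The Feynman--Kac formula reduces this to a bound for one oscillatory integral, which we check with four values of an explicit series.
\item \emph{Time dependence.} For large $K$, the variation of the profile is not a small error in the frozen-time method of \cite{CWZ,LSZ}. A Piola transformation converts it into a drift, which we keep in the frozen operator.
\item \emph{The nonlinearity.} We measure the streamwise force in a weaker norm than the transverse force. The interactions of nonzero modes then become subcritical at size $\nu$.
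\end{enumerate}

\medskip
\noindent\textbf{Notations.} The norm of $L^2(\Sigma)$ is $\|\cdot\|$, and $(f,g)=\int_\Sigma f\cdot g$ is \emph{bilinear}. When a frequency $k\ge1$ is fixed, unknowns carry the factor $e^{ikx}$ and test functions the factor $e^{-ikx}$, and $\na,\De,\dv,\curl$ are three-dimensional. Negative $k$ are treated by conjugation. We put $\na^\perp=(0,-\pa_z,\pa_y)$, $d=\min(y,1-y)$, and give $H^r$ the norm $\|g\|_r=\|g\|_{H^r(\Sigma)}+k^r\|g\|$. A hat denotes the $l$-th Fourier coefficient in $z$. The space $X+aX'$ has the norm $\inf_{g=g_1+g_2}(\|g_1\|_X+a^{-1}\|g_2\|_{X'})$. We fix
\[
\theta=\tfrac1{100},\qquad 0<\eta\ll\theta,\qquad s=\tfrac12-\eta .
\]
Constants may depend on $\eta$ and on the background flow, but not on $\nu,k,c$. We write $A\lx B$ for $A\le C\nu^{-C_1\eta}B$, where $C_1$ is an absolute constant.

\section{Resolvent estimates of the linearized operator}

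Let $\mathcal U_M$ be the set of real pairs $(U,b)$ on $\Sigma$, with $b=(0,b_2,b_3)$, such that $U$ has the wall values $0,1$ and
\[
\|U\|_{C^{3,\theta}}+\|b\|_{C^{1,\theta}}+\||\na U|^{-1}\|_{L^\infty}\le M .
\]
Put $N=|\na U|^{-2}\na U\cdot\na$ and $T=\na^\perp U\cdot\na$. The field $T$ is divergence free and tangent to the walls. The flow of $N$ from the lower wall gives $C^2$ coordinates $(Y,\varsigma)\in[0,1]\times\T$ with $Y=U$ and $N=\pa_Y$, in which $T$ is a nonvanishing multiple of $\pa_\varsigma$. The symbol $\cT$ stands for any of $1,\pa_x,T$.

Set $h=(\nu/k)^{1/3}$ and $A=i(U-c)-h^3\De$, where $\im c\ge-\epsilon_0h$. We study $H^2$ solutions of
\begin{equation}\label{res}
Au+h^3b\cdot\na u+\na q+k^{-1}we_1=f,\qquad w=\na U\cdot u,\qquad\dv u=0,\qquad u|_{\pa\Sigma}=0 .
\end{equation}
Note that $u_2,w\in H^2_0$. Let $\|v\|_{n,h}=\sum_{j\le n}h^j\|\na^jv\|$ and
\[
\|g\|_*=\sup\{|(g,\varphi)|:\ \|\varphi\|+k^{-1}\|T\varphi\|\le1\}.
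\]
Given a splitting $f=f^\flat+f^\sharp$, define
\begin{align*}
\cF&=\|f^\flat\|_2+h^{-\frac32}\big(\|f_\perp^\sharp\|+\|f^\sharp_1\|_*+kh\|f_1^\sharp\|\big),\\
\cN&=\|w\|_s+h^{\frac12}\|\na w\|+h^{\frac12}\|u_\perp\|_{2,h}.
\end{align*}

\begin{proposition}\label{resolvent}
Let $M,\Gamma_0>0$, and let $\mathcal K$ be a set of stable profiles that is compact in $C^3(\overline\Sigma)$. There are $\delta_0,\epsilon_0,\nu_0>0$ such that $\cN\ls\cF$ whenever $(U,b)\in\mathcal U_M$, $\operatorname{dist}_{C^3}(U,\mathcal K)\le\delta_0$, $\nu\le\nu_0$ and $kh\le\Gamma_0$.
\end{proposition}

In this section $\epsilon_0$ and $h$ are small, and $kh\le\Gamma_0$ unless we say otherwise. The symmetry $(y,U,c)\mapsto(1-y,1-U,1-\bar c)$, combined with conjugation, exchanges the walls, so we argue only at $y=0$.

\subsection{Estimates for the scalar operator and the pressure}
Let
\[
m=1+|U-c|/h,\qquad Z=H^{1-s}+h^{\frac12}L^2,\qquad Z_s=H^s+h^sL^2,\qquad Z'=Z_s+h^{\frac32}H^{-1}.
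\]
The embedding $H^{1-s}\subset C^\eta_YL^2_\varsigma$ and the fractional Hardy inequality give
\begin{equation}\label{layer}
\|m^{-1}g\|+\|g\|_{L^2(d<2h)}\ls h^{\frac12}\|g\|_Z,\qquad \|m^{-s}g\|+\|g\|_{L^2(d<2h)}\ls h^s\|g\|_{Z_s}.
\end{equation}
We fix a smooth cutoff $\vartheta_h=\vartheta(d/h)$ equal to $0$ for $d\le h$ and to $1$ for $d\ge2h$.

\begin{lemma}\label{scalar}
With Dirichlet conditions $A$ is invertible, and
\begin{gather}
h\|v\|_{2,h}\ls\|Av\|,\qquad h^{\frac12}\|v\|_{2,h}\ls\|Av\|_Z,\qquad h^{1-s}\|v\|_{2,h}\ls\|Av\|_{Z_s},\label{s1}\\
h^{1-s}\|v\|_{1,h}+h^{1-2s}\|v\|_{(Z')^*}\ls\|Av\|_{Z'}.\label{s2}
\end{gather}
\end{lemma}
\begin{proof}
Let $g=Av$. Pairing with $\bar v$ gives $h^3\|\na v\|^2\le\|g\|\|v\|+\epsilon_0h\|v\|^2$. Next pair with $\tanh((U-\re c)/h)\bar v$ and take the imaginary part. Since $\|v\|^2_{L^2(|U-\re c|<h)}\ls h\|v\|\|\na v\|$, we get $h\|v\|^2\ls\|g\|\|v\|+h^2\|v\|\|\na v\|$. Hence $h\|v\|_{1,h}\ls\|g\|$. Pairing with $\De\bar v$ gives
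\begin{equation}\label{s3}
h^3\|\De v\|^2\ls|(g,\De\bar v)|+\|v\|\|\na v\|+h\|\na v\|^2 .
\end{equation}
This proves the first bound, and the equation then gives $h\|mv\|\ls\|g\|$. Conjugating $A$ by $(L^2+|U-c|^2/h^2)^{r/2}$ produces a relative error $O(1/L)$. Taking $L$ large, we obtain $h\|m^{r+1}v\|\ls\|m^rg\|$ for $|r|\le1$.

With $r=-1$, \eqref{layer} gives the bounds for $\|v\|$ in the rest of \eqref{s1}. Mollifying at scale $h$ and multiplying by $\vartheta_h$, we can write
\begin{equation}\label{s4}
g=g_1+g_2,\qquad g_1\in H_0^1,\qquad h\|\na g_1\|+\|g_2\|\ls\min(h^{\frac12}\|g\|_Z,\ h^s\|g\|_{Z_s}).
\end{equation}
Inserting this in \eqref{s3} completes \eqref{s1}. With $r=s-1\le-s$ we get $\|v\|_{Z_s^*}\ls h^s\|m^sv\|\ls h^{2s-1}\|g\|_{Z_s}$. This gives \eqref{s2} for $g\in Z_s$. For $g\in H^{-1}$ it follows from \eqref{s1} by duality, since $A$ is symmetric, and from the first energy identity.
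\end{proof}

Let $P=\na q-f$ and $\tilde f=f^\sharp-h^3b\cdot\na u$.

\begin{lemma}\label{pressure}
For all $k\ge1$ we have $P=P^\flat+P^\natural+P^\sharp$, where $P^\flat=\na q^\flat-f^\flat$, $\dv P^\flat=-2iw$, $P_2^\flat|_{\pa\Sigma}=0$, and
\begin{gather*}
\|P^\flat\|_{1+r}\ls\|w\|_r+\|f^\flat\|_2\quad(r=0,s),\qquad \|P^\sharp+f^\sharp\|\ls\|\tilde f_\perp\|,\\
\|P^\natural\|_1\ls h^s\|P^\flat\|_{1+s}+h(\|\na w\|+\|u_\perp\|)+k\|\tilde f_1\| .
\end{gather*}
\end{lemma}
\begin{proof}
We have $\De q=-2iw+\dv(f^\flat+\tilde f)$. The stated conditions define $q^\flat$ as the solution of a Neumann problem, and its bound is elliptic regularity. Let $\De q'=ik\tilde f_1$ with Neumann conditions, and let $\na q''$ be the gradient part of $(0,\tilde f_\perp)$ in the Helmholtz decomposition. Then $\|q'\|_2\ls k\|\tilde f_1\|$, $\|q''\|_1\ls\|\tilde f_\perp\|$, and $H=q-q^\flat-q'-q''$ is harmonic.

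Put $\al^2=k^2+l^2$ and $h^3\kappa^2=h+h^3\al^2-ic$, with $\re\kappa\gtrsim|\kappa|\gtrsim\al+h^{-1}$. The second component of \eqref{res} reads
\[
h^3(\kappa^2-\pa_y^2)\hat u_2+\pa_y\hat H=\hat g_0-\hat P_2^\flat-\pa_y\hat q'+\hat g_1,\qquad g_0=(h-iU)u_2,\quad g_1=\tilde f_2-\pa_yq'' .
\]
Here $\hat g_1(0)=0$ and $\|\pa_y\hat g_1\|\ls\al\|\widehat{\tilde f_\perp}\|$. Also $|u_2|\ls|w|+d|u_\perp|$, so $\|g_0/(y(y+h))\|\ls\|\na w\|+\|u_\perp\|$. With $n_j=\pa_y\hat H(j)$ we have $\pa_y\hat H=n_0e^{-\al y}+O(y)(|n_0|+|n_1|)$. Integrate the equation against $e^{-\kappa y}$. The first term drops out because $u_2\in H_0^2$, and we obtain
\[
|n_0|\ls h(|n_0|+|n_1|)+|\kappa|^{-\frac12}\Big(h\Big\|\frac{\hat g_0}{y(y+h)}\Big\|+h^s\|y^{-s}\pa_y\hat P^\flat_2\|+\|\pa_y^2\hat q'\|+\|\pa_y\hat g_1\|\Big),
\]
with the analogous bound for $n_1$. Since $\|H\|_j^2\sim\sum_l\al^{2j-3}(|n_0|^2+|n_1|^2)$, we can write $H=H'+H''$, where $\|H'\|_2$ obeys the bound claimed for $P^\natural$ and $\|H''\|_1\ls\|\tilde f_\perp\|$. Take $P^\natural=\na(q'+H')$ and $P^\sharp=\na(q''+H'')-f^\sharp$.
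\end{proof}

Since $iku_1=-\dv u_\perp$, Lemma \ref{pressure} gives
\begin{equation}\label{P}
\|P^\natural\|_1\ls h^s(\cN+\cF),\qquad\|P_\perp^\sharp\|+kh\|P_1^\sharp\|\ls h^{\frac32}(\cN+\cF),\qquad\|P^\sharp\|\ls h^{\frac32}\cN+h^{\frac12}\cF.
\end{equation}
As $Au_\perp=-P_\perp-h^3b\cdot\na u_\perp$, it follows from \eqref{s1} that
\begin{equation}\label{L}
\|P\|_Z+h^{\frac12}\|u_\perp\|_{2,h}\ls\cL:=\|w\|+\cF+h^{\frac14}\cN .
\end{equation}

\subsection{Estimates at the viscous scale with no-slip boundary condition}
Taking the product of \eqref{res} with $\na U$, and taking its divergence, we find
\begin{equation}\label{w}
Aw+\na U\cdot P=-R,\qquad\dv P+2iw=-\varrho,\qquad\curl P=-\curl f,
\end{equation}
where
\[
R=h^3\big(2\na^2U:\na u+\na\De U\cdot u+\na U\cdot(b\cdot\na u)\big),\qquad\varrho=h^3\pa_ib_j\pa_ju_i .
\]
Both $R$ and $\varrho$ involve only $u_\perp$. Put $S=(\De U)I-2\na^2U$ and $\mathcal W\phi=\curl(\na U\times\na\phi)$, so that $\na U\De\phi-\na(\na U\cdot\na\phi)=\mathcal W\phi+S\na\phi$. For $\phi\in H_0^2$, test the first equation in \eqref{w} with $\De\phi$ and the second with $\na U\cdot\na\phi$. The sum is
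\begin{equation}\label{id}
(\De w,A\phi)=i(w,\phi\De U)-(P,S\na\phi)+(f,\mathcal W\phi)-(\varrho,\na U\cdot\na\phi)-(R,\De\phi).
\end{equation}
The field $\na U\times\na\phi$ involves only $T\phi$ and $\pa_x\phi$, and $(\mathcal W\phi)_1=-\pa_x\dv(\phi\na U)$. Therefore
\begin{equation}\label{force}
|(f^\sharp,\mathcal W\phi)|\ls h^{\frac32}\cF\sum_\cT\|\cT\phi\|_1,\qquad (f^\flat,\mathcal W\phi)=(\curl f^\flat,\na U\times\na\phi).
\end{equation}
In \eqref{id} we move the derivative from $\phi$ onto $P^\flat+P^\natural$ and onto $\curl f^\flat$, and use \eqref{P}. For $\|\phi\|_{2,h}\le h^{1/2}$ this yields
\begin{equation}\label{crude}
|(\De w,A\phi)+(R,\De\phi)|\ls\cF+h^{\frac12}\cN,\qquad|(R,\De\phi)|\ls h^{\frac12}\|u_\perp\|_{1,h}\ls\cL .
\end{equation}

\begin{lemma}\label{wall}
For every $\ve>0$ there is $C_\ve$ such that, for $h$ small depending on $\ve$,
\[
|(\De w,r)|\le\ve\cN+C_\ve\cL\qquad\text{if }r\in H_0^1,\quad\|r\|_{1,h}\le h^{\frac32}.
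\]
\end{lemma}
\begin{proof}
In this proof we measure lengths in units of $h$ and divide $U,c,A$ by $h$. Thus $A=i(U-c)-\De$ on $0<y<1/h$, and $U=\mu(hz)y+O(hy^2)$, where $\mu>0$ is the wall shear. By \eqref{crude} it suffices, given $\|r\|_{H^1}\le1$, to find $\phi\in H_0^2$ with
\[
\|\phi\|_{H^2}\le C_\ve,\qquad|(\De w,A\phi-r)|\le\ve\|\na w\| .
\]
We take $\phi=\phi_0-\phi_b$, where $\phi_0=A^{-1}r$ is bounded in $H^2$ and $\phi_b$ cancels $n=\pa_y\phi_0|_{y=0}$. The corrector at the other wall is built in the same way.

Let $\al=h(k^2+l^2)^{1/2}$ and $\kappa^2=1+\al^2-ic$. Then $(\kappa^2-\pa_y^2)\hat\phi_0=\hat r_1$ with $r_1=r+(1-iU)\phi_0$. Hence $|\kappa\hat n|\ls\sup_y|\hat r_1|/(1+y)$. Since $r_1/(1+y)$ is bounded in $H^1$, the trace inequality gives
\[
[n]:=\|\langle\al\rangle^{\frac12}\kappa\hat n\|_{\ell^2}\sim\langle c\rangle^{\frac12}\|n\|_{H^{1/2}}+\|n\|_{H^{3/2}}\ls1 .
\]

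\textbf{Step 1.} Constant wall shear $\mu$. Let $a^2=\al^2+\delta^2$ with $\delta$ small, and let $\Phi$ be the decaying solution of $(i\mu y+\kappa^2-1-\pa_y^2)\Phi=e^{-ay}$, $\Phi(0)=0$, on the half-line. The first estimate of \eqref{s1} holds on the half-line by the same proof, and persists with weights $e^{\delta_1y}$ for small $|\delta_1|$. In particular $|\Phi|\ls y^{1/2}e^{\delta_1y}$ for a small fixed $\delta_1>0$. Testing with $e^{-\kappa y}$ gives
\[
\Phi'(0)=(\kappa+a)^{-1}+O(|\kappa|^{-3/2}).
\]
On the other hand, $\Phi'(0)=\int_0^\infty e^{-ay}B\,dy$, with $B$ as in Lemma \ref{Airy}. This integral is continuous in the parameters and never vanishes for $a\ge0$. So $|\Phi'(0)|\gtrsim|\kappa|^{-1}$, uniformly in $\delta$.

Define $\phi_\mu[n]$ and $H_\mu[n]$ by the Fourier coefficients $\hat n\Phi/\Phi'(0)$ and $\hat ne^{-ay}/\Phi'(0)$. At the wall, $\phi_\mu=0$ and $\pa_y\phi_\mu=n$. Moreover $(i(\mu y-c)-\De)\phi_\mu=H_\mu$ and
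\[
\De H_\mu=\delta^2H_\mu,\qquad\|yH_\mu\|\ls\delta^{-\frac32}[n],\qquad\|e^{\delta y/2}H_\mu\|_{H^1}+\|e^{\delta y/2}\phi_\mu\|_{H^2}\le C_\delta[n].
\]

\textbf{Step 2.} Variable wall shear. Take a finite smooth partition $\sum_j\psi_j(hz)^2=1$ such that $|\mu-\mu_j|\le\delta'$ on the support of $\psi_j$. For small $h$ we have $\sum_j[\psi_jn]^2\ls[n]^2$. Let $\phi_b=\sum_j\psi_j\phi_{\mu_j}[\psi_jn]$, cut off in the middle of the channel. Then $\pa_y\phi_b=n$ at the wall, and
\[
A\phi_b=\sum_j\psi_jH_{\mu_j}[\psi_jn]+r_2,\qquad\|r_2\|_{H^1}\le C_\delta\delta'+o(1)\quad(h\to0).
\]
In the pairing with $\De w$ we move $\De$ onto the sum and use $\|w/y\|\ls\|\na w\|$. This gives $|(\De w,A\phi_b)|\le(C\delta^{1/2}+C_\delta\delta'+o(1))\|\na w\|$. Choose first $\delta$, then $\delta'$, then $h$.
\end{proof}

\subsection{Estimates in the critical layer}
Let $\beta$ be a mollification at scale $h$ of a $C^2$ extension of $|\na U|^2$. Define
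\[
K_n=\int_0^\infty t^n\exp\Big(-it\frac{U-c}h-\frac{\beta t^3}3\Big)dt .
\]
Integration by parts in $t$ gives $|K_n|\ls m^{-n-1}$ and $ih^{-1}(U-c)K_n+\beta K_{n+2}=nK_{n-1}+\delta_{n0}$. Consequently
\begin{equation}\label{K}
\na K_n=-\frac ih\na U\,K_{n+1}-\frac13\na\beta\,K_{n+3},\qquad AK_n=h(nK_{n-1}+\delta_{n0})+h^2\sum_{j=1}^6\beta_jK_{n+j}.
\end{equation}
The nonzero $\beta_j$ are constant multiples of $\De U$, $(|\na U|^2-\beta)/h$, $h\De\beta$, $\na U\cdot\na\beta$ and $h|\na\beta|^2$. They are bounded in $C^1$.

\begin{lemma}\label{pv}
Let $G$ vanish on the walls and be a finite sum of products $ag_1g_2$ with $\|a\|_{C^\theta}\|g_1\|_{1-s}\|g_2\|_{1-s}\le1$. Then $\Gamma(Y)=\int_{U=Y}G/|\na U|$, extended by zero, is bounded in $C^\eta(\R)$, and
\[
h^{-1}(G,K_0)=\int\frac{\Gamma(Y)\,dY}{i(Y-c)+h}+O(h^\eta)=O(1).
\]
\end{lemma}
\begin{proof}
The product of $G$ with the Jacobian, extended by zero, is bounded in $C^\eta_YL^1_\varsigma$. With $\xi=(U-c)/h$ we have $K_0-(1+i\xi)^{-1}=O(m^{-2})$. For fixed $\beta$, this difference has integral zero in $\re\xi$, because it is the Fourier transform of a continuous function that vanishes at $t=0$. Freezing $\beta$, $G$ and the Jacobian at the value of $Y$ nearest to $\re c$ costs $O(h^\eta)$. Finally, the Cauchy integral of a compactly supported H\"older function is bounded.
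\end{proof}

Call $\chi\in C_c^\infty(\Sigma)$ \emph{admissible} if, for some $\chi^\flat\in H_0^1$ with $\|\chi^\flat\|_{2-s}\ls1$,
\[
\|\chi-\chi^\flat\|_1+h\|\chi\|_2+h^2\|\chi\|_3\ls h^{\frac12}.
\]
Let $\chi'$ denote any component of $\chi,\na\chi,h\na^2\chi$, so that $\|\chi'\|_Z\ls1$. Let $X$ denote any component of $u_\perp$ or $h\na u_\perp$. A \emph{remainder} $\cR$ is a finite sum of terms of size $O(\cF)$ and of terms
\[
\text{(R1)}\ \ (X,a\chi'K_j),\qquad\text{(R2)}\ \ h^{-1}(P,a\chi'K_{j+1}),\qquad\text{(R3)}\ \ h(\De w,a\chi'K_j).
\]
Here $j\ge0$, and $a$ is bounded in $C^\theta$ in (R1) and (R2), and in $C^1$ in (R3). By \eqref{layer}, \eqref{L} and Lemma \ref{wall},
\begin{equation}\label{rem}
|\cR|\le\ve\cN+C_\ve\cL .
\end{equation}

\begin{lemma}\label{key}
For admissible $\chi$,
\[
(\De w,\chi)=h^{-1}(G[P,\chi],K_0)+\cR,\qquad G[P,\chi]=a_0P\cdot\na\chi+\sum_\cT(\mathbf a_\cT\cdot P)\,\cT\chi .
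\]
The coefficients $a_0,\mathbf a_\cT$ are fixed smooth functions of $\na U\neq0$, $\na^2U$ and $\na^3U$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Reduction formulas. Let $g=a\chi$ with $a$ bounded in $C^{1,\theta}$. Green's formula reads
\begin{equation}\label{Green}
(Av,gK_n)=(v,gAK_n)+h^3(\na v,K_n\na g)-h^3(v,\na g\cdot\na K_n).
\end{equation}
If $v$ is $w$ or a component of $u_\perp$, then \eqref{Green} and \eqref{K} give
\begin{equation}\label{r1}
(n+1)h^{-1}(v,gK_n)=h^{-2}(Av,gK_{n+1})+\text{(R1)}.
\end{equation}
By \eqref{K}, $h^{-1}gK_{n+1}\na U=i\na(gK_n)-iK_n\na g+\frac i3gK_{n+3}\na\beta$, and the same holds with $\na^\perp$. We pair these identities with $h^{-1}P$ and use the last two equations of \eqref{w}:
\begin{align}
h^{-2}(\na U\cdot P,gK_{n+1})&=-2h^{-1}(w,gK_n)-ih^{-1}(P\cdot\na g,K_n)+\cR,\label{r2}\\
h^{-2}(\na^\perp U\cdot P,gK_{n+1})&=-ih^{-1}(f,\na^\perp(gK_n))-ih^{-1}(P\cdot\na^\perp g,K_n)+\cR.\label{r3}
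\end{align}
Combining \eqref{r1} for $v=w$ with the first equation of \eqref{w} and with \eqref{r2}, we obtain
\begin{equation}\label{r4}
(n-1)h^{-1}(w,gK_n)=ih^{-1}(P\cdot\na g,K_n)+\cR .
\end{equation}

Now put $\phi=h^{-1}\chi K_0$. Since $TU=0$, we have $\cT\phi=h^{-1}(K_0\cT\chi+a\chi K_3)$, and so $\|\cT\phi\|_1\ls h^{-3/2}$. We claim that
\begin{equation}\label{r5}
|(f,\mathcal W\phi)|+h^{-1}|(f,\na^\perp(gK_n))|\ls\cF .
\end{equation}
For $f^\sharp$ this follows from \eqref{force} and $\|\na(gK_n)\|\ls h^{-1/2}$. For $f^\flat$, integration by parts leaves terms $h^{-1}(a\curl f^\flat\,\cT\chi,K_j)$. These are bounded by \eqref{layer} if $j\ge1$. If $j=0$, use Lemma \ref{pv} for $\chi^\flat$ and \eqref{layer} for $\chi-\chi^\flat$.

\textbf{Step 2.} The inviscid terms of \eqref{id}. By \eqref{K},
\[
A\phi-\chi=h\chi\sum_j\beta_jK_j-2h^2\na\chi\cdot\na K_0-h^2K_0\De\chi,
\]
so the left side of \eqref{id} is $(\De w,\chi)+\text{(R3)}$. The term with $\varrho$ is of type (R1). Define $a_1,a_2\in C^{1,\theta}$ by $S\na U=a_1\na U+a_2\na^\perp U$. Then
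\[
S\na\phi=\na(a_1\phi)+\na^\perp(a_2\phi)+\sum_\cT\mathbf a'_\cT\cT\phi
\]
with $\mathbf a'_\cT\in C^\theta$. Let $a_0=\De U-2a_1$. By \eqref{w}, \eqref{r5}, and \eqref{r4} with $n=0$,
\begin{align*}
i(w,\phi\De U)-(P,S\na\phi)&=ih^{-1}(w,a_0\chi K_0)-\sum_\cT h^{-1}(\mathbf a_\cT'\cdot P\,\cT\chi,K_0)+\cR\\
&=h^{-1}\Big(P\cdot\na(a_0\chi)-\sum_\cT\mathbf a_\cT'\cdot P\,\cT\chi,\ K_0\Big)+\cR .
\end{align*}

\textbf{Step 3.} The viscous commutator. We have $h^3\De\phi=-|\na U|^2\chi K_2+h\sum a\chi'K_j$. The coefficients of $\na u$ in $h^{-3}R$ are bounded in $C^{1,\theta}$. One integration by parts, followed by \eqref{r1}, gives
\[
(R,\De\phi)=h^{-1}(u_\perp,\mathbf a\chi K_3)+\text{(R1)}=-\tfrac14h^{-2}(P_\perp,\mathbf a\chi K_4)+\text{(R1)},
\]
with $\mathbf a$ bounded in $C^{1,\theta}$. Decompose $\mathbf a$ along $\na U$ and $\na^\perp U$, and apply \eqref{r2}--\eqref{r5} with $n=3$. The terms that remain are of type (R2). Hence $(R,\De\phi)$ is a remainder.
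\end{proof}

\begin{lemma}\label{apriori}
For all $(U,b)\in\mathcal U_M$ and small $h$, we have $\cN\ls\|w\|+\cF$.
\end{lemma}
\begin{proof}
Expanding $w$ in a sine series in $y$, we find $\chi^0=\chi^\flat+\chi^\sharp$, with both parts in $H_0^1$, such that
\[
\|\chi^\flat\|_{2-s}+h^{-\frac12}\|\chi^\sharp\|_1\ls1,\qquad \|w\|_s+h^{\frac12}\|\na w\|\ls|(\De w,\chi^0)| .
\]
Truncate the series of $\chi^0$ at transverse frequency $1/h$ and multiply by $\vartheta_h$. By \eqref{layer} and the Poincar\'e inequality near the walls, the result $\chi$ is admissible and $\|\chi-\chi^0\|_{1,h}\ls h^{3/2}$. So Lemma \ref{wall} controls $(\De w,\chi^0-\chi)$.

Apply Lemma \ref{key} to $\chi$. The function $G[P^\flat,\chi^\flat]$ vanishes on the walls, because $P_2^\flat$ and $\chi^\flat$ do. By Lemma \ref{pv} it contributes $O(\|P^\flat\|_1)$. By \eqref{layer} and \eqref{P},
\begin{equation}\label{rest}
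h^{-1}|(G[P^\natural+P^\sharp,\chi^\flat],K_0)|\ls\cF+h^{3s-1}\cN,\qquad h^{-1}|(G[P,\chi-\chi^\flat],K_0)|\ls\|P\|_Z .
\end{equation}
With \eqref{L} and \eqref{rem} we get $\cN\le C\ve\cN+C_\ve\cL$. Choose $\ve$ and then $h$ small.
\end{proof}

\subsection{Proof of Proposition \ref{resolvent}}
Since $\|w\|\le k^{-s}\cN$, Lemma \ref{apriori} proves the proposition for large $k$. If the proposition fails, there is therefore a sequence of solutions, with $k$ fixed, along which
\[
h\to0,\qquad\liminf\im c/h\ge0,\qquad\|w\|=1,\qquad\cN\ls1,\qquad\cF\to0,
\]
and the profiles converge in $C^3$ to an element of $\mathcal K$. We omit the index, pass to subsequences freely, and mark limits with $\infty$.

By compactness, $w\to w_\infty\ne0$ in $L^2$. Then $q^\flat\to q_\infty$ in $H^2$, and $P\to\na q_\infty$ in $Z$ by \eqref{P}. Since $h^3\De w$ and $R$ tend to zero in $L^2$, \eqref{w} shows that $c$ is bounded and that
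\begin{equation}\label{lim}
i(U_\infty-c_\infty)w_\infty=-\na U_\infty\cdot\na q_\infty,\qquad\De q_\infty=-2iw_\infty,\qquad\pa_yq_\infty|_{\pa\Sigma}=0 .
\end{equation}
Thus $q_\infty\neq0$ solves \eqref{Ray}, and stability forces $c_\infty\in\R$. We have
\begin{equation}\label{divform}
\dv\big((U_\infty-c_\infty)^{-2}\na q_\infty\big)=0
\end{equation}
away from the critical level. Testing with $\bar q_\infty$ excludes $c_\infty\notin[0,1]$. By symmetry, it remains to exclude $c_\infty\in[0,1)$.

\smallskip
\textbf{Step 1.} The remainders tend to zero. Let $\chi=\vartheta_h\chi_0$, where $\chi_0$ is smooth and fixed, and assume one of the following:
\begin{itemize}
\item[(i)] $\chi_0\in C_c^\infty(\Sigma)$;
\item[(ii)] $|c|/h\to\infty$, and $\chi_0$ vanishes at $y=0$ and for $y\ge\frac12$.
\end{itemize}
Let $D$ be empty in case (i) and $D=\{y<2h\}$ in case (ii). Then $\|m^{-1}1_D\|=o(h^{1/2})$. We may assume that the coefficients $a$ converge uniformly. Up to a uniformly small function and a bounded function supported in $D$, we may then replace $a\chi'$ by $g=\vartheta_hg_0$, where $g_0$ is smooth, fixed, and supported near the support of $\chi_0$. For (R3) we also use that $h\na(a\chi'-g)=o(1)+O(1_D)$.

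In (R2), the part $P^\sharp$ contributes $o(1)$ by \eqref{P}. For $P^\flat+P^\natural$, write $K_{j+1}=ihNK_j+O(hm^{-1})$ and integrate by parts. The result is $o(1)$, because $P^\flat+P^\natural$ is bounded in $H^1$ and is $O(h^{1/2})$ in $L^2(D)$.

In (R1), an integration by parts reduces the case $X=h\na u_\perp$ to the case $X=u_\perp$. By \eqref{Green}, $(j+1)(u_\perp,gK_j)=-h^{-1}(P_\perp,gK_{j+1})+o(1)$, which tends to zero by the case (R2).

In (R3), apply \eqref{crude} to $\phi=gK_{j+1}$. The term $(R,\De\phi)$ is of type (R1) up to $o(1)$, and $\|\na(A\phi-(j+1)hgK_j)\|=o(h^{1/2})$. Hence $h(\De w,gK_j)\to0$.

We also claim that $(\De w,\chi_0-\chi)\to0$. Only case (ii) needs an argument. The functions $W(\xi,z)=w(h\xi,z)$ have $\pa_\xi W$ bounded in $L^2$. Apply \eqref{crude} to $\phi=\varphi(y/h,z)$ with $\varphi\in C_c^\infty(\R_+\times\T)$. Since $\|\na(A\phi+ic\phi)\|\ls h^{1/2}$, we get $|h(\De w,\phi)|\ls h/|c|\to0$. So the weak limit of $\pa_\xi W$ is independent of $\xi$. It lies in $L^2(\R_+\times\T)$, so it is zero, and the claim follows.

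We can now pass to the limit in Lemma \ref{key}. Both terms in \eqref{rest} are $o(1)$, the second because $\chi-\chi_0$ is supported in $D$. In Lemma \ref{pv} the functions $\Gamma$ converge uniformly with bounded $C^\eta$ norm, so the Cauchy integrals converge. We use \eqref{lim} for the component of $\na q_\infty\cdot\na\chi_0$ along $\na U_\infty$, and obtain
\begin{equation}\label{limid}
(w_\infty,\De\chi_0+a_0N\chi_0)=\lim_{\ve\downarrow0}\int_\Sigma\frac{\sum_\cT(\mathbf a''_\cT\cdot\na q_\infty)\,\cT\chi_0}{i(U_\infty-c_\infty)+\ve}.
\end{equation}
The coefficients and vector fields here are those of $U_\infty$. They are bounded, and smooth in $\Sigma$.

\smallskip
\textbf{Step 2.} The case $c_\infty\in(0,1)$. Take $\chi_0=\chi e^{-itU_\infty}$ with $\chi\in C_c^\infty$. Since $\cT$ commutes with the exponential, the right side of \eqref{limid} is $\int\Gamma e^{-itY}(i(Y-c_\infty)+0)^{-1}dY$ with a fixed H\"older function $\Gamma$. This tends to zero as $t\to+\infty$. Indeed, if $\Gamma(c_\infty)=0$ this is the Riemann--Lebesgue lemma, and for smooth $\Gamma$ the integral equals $\int_0^\infty\hat\Gamma(t+t')e^{it'c_\infty}dt'$.

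Put $I_\chi=(w_\infty,\chi e^{-itU_\infty})$. We have shown that for each $\chi$ there are $\chi_1,\chi_2\in C_c^\infty$ with $t^2I_\chi=tI_{\chi_1}+I_{\chi_2}+o(1)$. Starting from $I_\chi=o(1)$ and using this twice, we get $I_\chi=o(t^{-2})$. So \eqref{out} holds, which contradicts stability.

\smallskip
\textbf{Step 3.} The case $c_\infty=0$. Let $\mu=\pa_yU_\infty(0,\cdot)>0$ and $q_0=q_\infty(0,\cdot)$. It suffices to prove that $q_0=0$. In that case Hardy's inequality gives $\na q_\infty/y\in L^2$ and $q_\infty/y^2\in L^2$, so we may test \eqref{divform} with $\bar q_\infty$ and conclude that $q_\infty=0$.

\emph{Case 3.1: $|c|/h\to\infty$.} Let $\zeta\in C_c^\infty(\R_+)$ have integral $1$, and let $\psi(z)$ be smooth. With $\xi=y/\ve$, take $\chi_0=-y\psi\int_\xi^\infty\zeta$ in \eqref{limid}. Since $\cT\chi_0=O(y)$, we obtain $\ve^{-1}(w_\infty,(2\zeta+\xi\zeta')\psi)\to0$ as $\ve\to0$. By \eqref{lim},
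\[
\pa_yq_\infty=-y\Big(iw_\infty+\frac{\mu'}\mu\pa_zq_\infty\Big)+O(y^2)(|w_\infty|+|\pa_zq_\infty|).
\]
Test $\De q_\infty=-2iw_\infty$ with $\ve^{-1}\zeta(\xi)\psi$, insert this formula, and let $\ve\to0$. The result is $q_0''-(\mu'/\mu)q_0'-k^2q_0=0$. Multiplying by $\bar q_0/\mu$ and integrating gives $q_0=0$.

\emph{Case 3.2: $-ic/h\to\la$ with $\re\la\ge0$.} Put $y=h\xi$ and $(\mathsf u,\mathsf v,\mathsf w)=(hu_1,u_2,hu_3)$. Since $\cN\ls1$, the functions $\mathsf w$ and $\mathsf v/\xi$ are bounded in $L^2$, and $\mathsf v_\xi$ is bounded in $L^2_{\rm loc}$. Hence $ik\mathsf u=-\mathsf v_\xi-\mathsf w_z$ is bounded in $L^2_{\rm loc}H_z^{-1}$. The drift disappears in the limit, since $\|u_1\|\ls h^{-1}$ by \eqref{s1}. With $\mathsf A=i\mu\xi+\la-\pa_\xi^2$, the weak limits satisfy
\[
\mathsf A\mathsf w=-q_0',\qquad\mathsf A(ik\mathsf u)=k^2q_0-i(\mu\mathsf v+\mu'\xi\mathsf w).
\]
These equations hold against test functions of bounded support that vanish at $\xi=0$, which encodes the Dirichlet conditions. In the same sense,
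\begin{equation}\label{deck}
\mathsf A\mathsf v_\xi=q_0''-k^2q_0+i\mu\mathsf v+2i\mu'\xi\mathsf w .
\end{equation}
It follows that $q_0\in H^2$. For almost every $z$, \eqref{deck} is an ordinary differential equation with $\mathsf v(0)=\mathsf v_\xi(0)=0$ and $\mathsf v/\xi\in L^2$.

Let $B$ be as in Lemma \ref{Airy}, and let $\Theta$ be the decaying solution of $\mathsf A\Theta=1$, $\Theta(0)=0$. Then $\mathsf w=-q_0'\Theta$, $\Theta^{(n)}=O(\xi^{-n-1})$, and $\mathsf A\Theta^{(n)}=-in\mu\Theta^{(n-1)}$ for $n\ge1$. At $\xi=0$,
\[
\Theta'=b_0:=\int_0^\infty B\ne0,\qquad\Theta'''=\la b_0,\qquad\Theta^{(5)}=\la^2b_0-3i\mu .
\]
Differentiating \eqref{deck} gives $\mathsf A\mathsf v_{\xi\xi}=-2(\mu'/\mu)q_0'(\Theta'''-\la\Theta')$. The growth condition on $\mathsf v$ excludes the growing Airy function and forces $\int_0^\infty\mathsf v_{\xi\xi}=0$. Therefore
\[
\mathsf v_{\xi\xi}=\frac{\mu'q_0'}{2i\mu^2}\big(\Theta^{(4)}-2\la\Theta''-\la B\big).
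\]
Now evaluate \eqref{deck} at $\xi=0$, and use $\la b_0+B'(0)=-i\mu\int\xi B$. We obtain
\begin{equation}\label{SWeq}
q_0''-\frac{\mu'}\mu\,\mathsf F(\mu,\la)\,q_0'-k^2q_0=0,\qquad\mathsf F=\frac32-\frac\la2\int_0^\infty\xi B\,d\xi .
\end{equation}
By Lemma \ref{nowall}, $q_0=0$. This proves Proposition \ref{resolvent}.\qed

\section{Space-time estimates of the linearized system}

For a fixed frequency $k$, consider
\begin{equation}\label{lin}
\pa_tu+ikUu+\nu V\cdot\na u+we_1-\nu\De u+\na p=F,\qquad\dv u=0,\qquad u|_{\pa\Sigma}=u|_{t=0}=0,
\end{equation}
where $w=\na U\cdot u$. Let $\gamma=kh=\nu^{1/3}k^{2/3}$ and $\tg=\min(\gamma,1)$. On a time interval $(0,t_*)$, define
\begin{align*}
\|v\|_E&=\|v\|_{L^\infty L^2}+\gamma^{\frac12}\|v\|_{L^2L^2}+\nu^{\frac12}\|\na v\|_{L^2L^2},\\
\|u\|_\cX&=\|ku\|_E+\|Tu_\perp\|_E+\tg\|\na u\|_E+k^{\frac12}\|w\|_{L^2H^{1/2}}+\|\na p\|_{L^2L^2},\\
\|F\|_\cY&=\inf_{F=F^\flat+F^\sharp}\Big\|\,\|F^\flat\|_2+\nu^{-\frac12}\big(\|F_\perp^\sharp\|+\|F^\sharp_1\|_*+\tg\|F_1^\sharp\|\big)\Big\|_{L^2_t}.
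\end{align*}

\begin{proposition}\label{st}
Let $M$ and $\mathcal K$ be as in Proposition \ref{resolvent}. There are $\delta_1,\epsilon,\nu_0>0$ with the following property. Suppose that $\nu\le\nu_0$ and that, for $t,t'\in[0,t_*]$ with $|t-t'|\le\nu^{-2/5}$,
\begin{gather*}
(U,V)(t)\in\mathcal U_M,\qquad\operatorname{dist}_{C^3}(U(t),\mathcal K)\le\delta_1,\qquad\|\nu^{-1}\pa_tU(t)\|_{C^{1,\theta}}\le M,\\
\|(\nu^{-1}\pa_tU,V)(t)-(\nu^{-1}\pa_tU,V)(t')\|_{L^\infty}\le M\nu^{\frac1{10}}.
\end{gather*}
Then $\|e^{\epsilon\nu^{1/3}t}u\|_\cX\lx\|e^{\epsilon\nu^{1/3}t}F\|_\cY$, uniformly in $t_*$.
\end{proposition}

We first prove this for time-independent $(U,V)=(U,b)$, with the weight $e^{\epsilon_0\nu^{1/3}t}$, which we omit from the notation. By causality we may take $t_*=\infty$. The Laplace transform in time turns \eqref{lin} into \eqref{res}, with $(f,q)$ the transforms of $(F,p)/k$. The generator is a lower-order perturbation of the Stokes operator and has compact resolvent. So bounds for \eqref{res} on $\im c\ge-\epsilon_0h$ exclude spectrum there, and give weighted $L^2_t$ bounds by Plancherel's theorem.

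\subsection{High frequencies: frozen-time case}
Let $\gamma\ge\Gamma_0$, with $\Gamma_0$ large depending on $M$. Since $h^3k^2=\gamma^2h$ and $k^{-1}=h/\gamma$, pairing \eqref{res} with $\bar u$ gives $h^3k\|\na u\|\ls\|f\|$. Lemma \ref{pressure} with $f^\flat=0$ then gives
\[
\|\na q\|\ls k^{-1}(\|u\|+h\|\na u\|)+h^3\|\na u\|+\|f\|\ls\|f\| .
\]
Thus $\na p$, $\nu k\na u$ and $(\pa_t+ikU-\nu\De)u$ are bounded in $L^2L^2$ by $\|F\|_{L^2L^2}$. Pairing the last of these with $\De\bar u$ gives $\|\na u\|_E\ls\nu^{-1/2}\|F\|_{L^2L^2}$. This controls the rest of $\|u\|_\cX$. Finally, $\nu^{-1/2}\|F\|_{L^2L^2}\ls\|F\|_\cY$ because $k\ge\nu^{-1/2}$.

\subsection{Low frequencies: frozen-time case}
Let $\gamma\le\Gamma_0$. Then $h\gtrsim\nu^{1/2}$, and for a suitable splitting $k^{1/2}\|\cF\|_{L^2_t}\ls\|F\|_\cY$. Proposition \ref{resolvent}, interpolation and Lemma \ref{pressure} give $\|w\|_{1/2}+k\|\na q\|\lx\cF$. This bounds the last two terms of $\|u\|_\cX$. Next,
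\[
A(ku)=-kP-we_1-h^3b\cdot\na(ku),\qquad A(Tu_\perp)=-TP_\perp-h^3T(b\cdot\na u_\perp)-h^3[\De,T]u_\perp .
\]
By \eqref{P}, $\|kP+we_1\|_{Z_s}+\|A(Tu_\perp)\|_{Z'}\ls\cF$. The drift in the first equation is absorbed by \eqref{s1}. Lemma \ref{scalar} now yields
\begin{equation}\label{der}
h^{\frac12}\|ku\|_{2,h}+h^{\frac12}\|Tu_\perp\|_{1,h}+\|(ku,Tu_\perp)\|_{(Z')^*}\lx\cF .
\end{equation}
Since $\gamma=kh$ and $\nu=kh^3$, this gives all the $L^2_t$ norms in $\cX$.

For the $L^\infty_t$ norms, write $(\pa_t+ikU-\nu\De)v=kg$, where $v=ku$ or $v=Tu_\perp$. The energy identity gives
\[
\|v\|_{L^\infty L^2}^2\ls k\|g\|_{L^2Z'}\|v\|_{L^2(Z')^*}+\gamma\|v\|^2_{L^2L^2}\lx\|F\|_\cY^2 .
\]
For $v=ku$ we have $g\in L^2Z_s$. Pairing with $\De\bar v$ and using \eqref{s4} and \eqref{der}, we get
\[
\|\na v\|^2_{L^\infty L^2}\ls k\int\Big((\|v\|+h\|\na v\|+\|\na g_1\|)\|\na v\|+\|g_2\|\|\De v\|\Big)dt\lx h^{-2}\|F\|^2_\cY .
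\]
This completes the frozen-time estimate.

\subsection{The full problem}
\begin{proof}[Proof of Proposition \ref{st}]
Consider a time window of length at most $3\nu^{-2/5}$, starting at $t_0$. Put $U_0=U(t_0)$. Let $\Xi$ be a mollification of $\na U_0$ at a small fixed scale, so that $\Xi\cdot\na U(t)\gtrsim1$ in the window. Move each point along its $\Xi$-trajectory to the place where $U(t)$ takes the value that $U_0$ had at that point. This defines a diffeomorphism $\Psi_t$ that fixes the walls and satisfies $U(t)\circ\Psi_t=U_0$. It is bounded in $C^3$ by the implicit function theorem, and
\[
\pa_t\Psi=-\Big(\frac{\pa_tU}{\Xi\cdot\na U}\,\Xi\Big)\circ\Psi,\qquad\|\Psi-\mathrm{id}\|_{C^1}\ls\nu^{\frac35},\qquad\|\Psi-\mathrm{id}\|_{C^2}\ls\nu^{\frac3{10}} .
\]
Extend $\Psi$ by the identity in $x$. Let $\tilde u=(\det D\Psi)(D\Psi)^{-1}u\circ\Psi$, define $\tilde F$ in the same way, and let $\tilde p=p\circ\Psi$. Then $\tilde u$ is divergence free and $\na U_0\cdot\tilde u=(\det D\Psi)\,w\circ\Psi$. The transformation maps level curves to level curves and does not mix $u_1$ with $u_\perp$. So it preserves the norms $\cX$ and $\cY$ up to constants.

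The terms $ikUu$ and $we_1$ transform exactly. Hence $\tilde u$ solves the frozen system with profile $U_0$ and drift $b=(V-\nu^{-1}\pa_t\Psi)(t_0)$, which is bounded in $C^{1,\theta}$. The force is $\tilde F+F'$, where
\[
|F'|\ls\nu^{\frac35}|\na\tilde p|+\nu\big(\nu^{\frac35}|\na^2\tilde u|+\nu^{\frac1{10}}|\na\tilde u|+|\tilde u|\big).
\]
Thus $\|F'\|_\cY\ls\nu^{-1/2}\|F'\|_{L^2L^2}\ls\nu^{1/10}\|\tilde u\|_\cX$, and $F'$ can be absorbed. The frozen-time estimate therefore holds for \eqref{lin} on every such window, for solutions that vanish at $t_0$.

Let $I_j=[j-1,j]\nu^{-1/3}\cap[0,t_*]$ and $n=\lfloor\nu^{-1/15}\rfloor$. Apply the window estimate on $I_{j-2n}\cup\dots\cup I_j$ to $\zeta(t)u$, where $\zeta$ rises from $0$ to $1$ on $I_{j-2n}$. If $j\le2n$, no cutoff is needed. We get
\[
\|u\|_{\cX(I_j)}\lx\sum_{i\le j}e^{-\epsilon_0(j-i)}\|F\|_{\cY(I_i)}+\nu^{-1}e^{-2\epsilon_0n}\|u\|_{\cX(I_{j-2n})}.
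\]
Multiply by $e^{\epsilon j}$ with $\epsilon=\epsilon_0/2$ and take the $\ell^2$ norm in $j$. The last term is absorbed, and Young's inequality finishes the proof.
\end{proof}

\section{Nonlinear stability}

We begin with the interaction of two nonzero modes. Both are measured in the norm $\cX$ of a profile $U$ as in Proposition \ref{st}.

\begin{lemma}\label{bil}
Let $u,u'$ be divergence free, vanish on the walls, have nonzero frequencies $j,l$ in $x$, and satisfy $\|u\|_\cX=\|u'\|_\cX=1$. Let $F=u\cdot\na u'+u'\cdot\na u$. If $j+l\ne0$, then $\|F\|_\cY\lx\nu^{-11/12}$. If $j+l=0$, then
\[
\|F_\perp\|_{L^2L^2}\lx\nu^{-\frac5{12}},\qquad\|F_\perp\|_{L^1L^2}\lx\nu^{-\frac12},\qquad\|F_1\|_{L^2L^2}\ls\nu^{-\frac23}.
\]
\end{lemma}
\begin{proof}
In the estimates we write $j,l,k$ for $|j|,|l|,|j+l|$, and $L^{p,q}=L^p_YL^q_\varsigma$. We have $u\cdot\na=u_1\pa_x+wN+u_\tau T$, where $u_\tau=u\cdot\na^\perp U/|\na U|^2$. By incompressibility, $|\na w|\ls|ju|+|Tu_\perp|$. We use the one-dimensional interpolation inequalities in $Y$ and in $\varsigma$, the bound $\|g\|_{L^{\infty,4}}^4\ls\|g\|_{L^6}^3\|\na g\|\ls\|g\|\|\na g\|^3$, and the trace embeddings $H^{1-s}\subset L^{\infty,2}$ and $H^{3/4}\subset L^{\infty,4}$. They give
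\begin{align*}
&\text{(a)}\ \|u\|_{L^\infty L^{\infty,4}}\ls j^{-\frac14}\nu^{-\frac14},&&\text{(b)}\ \|u\|_{L^\infty L^{\infty,2}}\ls\nu^{-\frac16},\\
&\text{(c)}\ \|u_\perp\|_{L^\infty L^{2,\infty}}\ls j^{-\frac12},&&\text{(d)}\ \|ju_\perp\|_{L^2L^{2,4}}+\|u_\perp\|_{L^2L^{2,\infty}}\ls\nu^{-\frac16},\\
&\text{(e)}\ \|(ju,Tu_\perp,\tg_j\na u)\|_{L^2L^{\infty,2}}\ls\nu^{-\frac13},&&\text{(f)}\ \tg_j\|ju\|_{L^2L^{2,\infty}}\ls\nu^{-\frac14},\\
&\text{(g)}\ \|Nu_\perp\|_{L^4L^{2,\infty}}\ls\nu^{-\frac5{12}},&&\text{(h)}\ \|Nu_\perp\|_{L^2L^{2,\infty}}\ls\nu^{-\frac12},\\
&\text{(i)}\ \|w\|_{L^2L^{\infty,2}}+\|w\|_{L^4L^{\infty,2}}\lx1,&&\text{(j)}\ \|w\|_{L^2L^{\infty,4}}\ls j^{-\frac14}\nu^{-\frac1{12}} .
\end{align*}
We put all of $F$ in $F^\sharp$ and show that each of its three norms is $\lx\nu^{-5/12}$ in $L^2_t$.

\emph{The norm $\|F_\perp\|$.} For $u_1\pa_xu'_\perp$ use (a) and (d). For $u_\tau Tu'_\perp$ use (c) and (e). For $wNu_\perp'$ use (i) and (g).

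\emph{The norm $\tg_k\|F_1\|$.} The terms with $\pa_x$ add up to $\pa_x(u_1u_1')$. By symmetry we may take $l\ge j$ for this term, and then (b) and (f) apply. By (c) and (e),
\begin{equation}\label{F1}
\|u_\perp\cdot\na u_1'\|_{L^2L^2}\ls j^{-\frac12}\tg_l^{-1}\nu^{-\frac13}.
\end{equation}
This suffices, because $\tg_k\le\tg_j+\tg_l$, $\tg_jj^{-1/2}\le\nu^{1/4}$ and $\tg_l\ge\nu^{1/3}$.

\emph{The norm $\|F_1\|_*$.} If $k\ge\nu^{-1/2}$, it is bounded by the previous norm, so let $k\le\nu^{-1/2}$. By duality, $\|Tg\|_*\le k\|g\|$ and $\|g\|_*\ls k^{1/4}\|g\|_{L^{2,4/3}}$. Write $u_\tau Tu_1'=T(u_\tau u_1')-u_1'Tu_\tau$. By (d), (a), (c) and (e), $(j+l)\|u_\tau u_1'\|_{L^2L^2}\ls\nu^{-5/12}$. Up to exchanging $u$ and $u'$, the remaining terms are $u_1\pa_xu_1'$, $u_1Tu_\tau'$ and $wNu_1'$. By (a) and (j) they contribute at most
\[
k^{\frac14}j^{-\frac14}\big(\nu^{-\frac14}\gamma_l^{-\frac12}+\nu^{-\frac1{12}}\tg_l^{-1}\big)\ls\nu^{-\frac5{12}},
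\]
where we used $k/j\ls\min(l,\nu^{-1/2})$.

If the output frequency is zero, the bound for $\|F_\perp\|_{L^2L^2}$ is unchanged. The $L^1L^2$ bound follows from (d), (e), (h) and (i), and the bound for $F_1$ is \eqref{F1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} The streak. The two-dimensional flow $V^s$ is global and decays exponentially. Its datum lies in $W^{2,p}\cap H_0^1$ for all $p<\infty$. The condition $\De U^{\rm in}|_{\pa\Sigma}=0$ is the compatibility condition for $U^s$. By $L^p$ maximal regularity for the Stokes system and by Schauder estimates, $V^s$ and $\pa_\tau U^s$ are bounded in the parabolic H\"older class $C^{3/2,3/4}$, and $U^s$ is bounded in $C^{7/2,7/4}$. These bounds are uniform for $\tau\ge0$ and $\delta\le1$. Moreover $\int_0^\infty\|\na V^s\|_{L^\infty}d\tau\ls1$ and $U^s\to y$.

The profile $y$ is stable by Lemma \ref{planar}. So the profiles of the reference streak, together with $y$, form a set $\mathcal K$ of stable profiles that is compact in $C^3$. The energy method shows that $U^s$ stays within $O(\delta)$ of the reference profile in $L^2$. By interpolation, it stays as close to $\mathcal K$ in $C^3$ as we wish when $\delta$ is small.

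\smallskip
\textbf{Step 2.} The bootstrap. Let $u=v_{\ne}$ and $\bar F=-\overline{u\cdot\na u}$. Write $\bar v_\perp=\nu(V^s+r)$ and $\bar v_1=U^s+r^a+r^b$, where
\begin{align*}
&\pa_\tau r-\De r+(V^s+r)\cdot\na r+r\cdot\na V^s+\na\pi=\nu^{-2}\bar F_\perp,&&r(0)=0,\\
&\pa_\tau r^a-\De r^a+V^s\cdot\na r^a=-r\cdot\na U^s,&&r^a(0)=0,\\
&\pa_\tau r^b-\De r^b+(V^s+r)\cdot\na r^b=\nu^{-1}\bar F_1-r\cdot\na r^a,&&r^b(0)=\bar v_1^{\rm in}-U^{\rm in},
\end{align*}
with Dirichlet conditions. Let $J$ be the spectral projection of the Dirichlet Laplacian of $\Sigma$ onto frequencies at most $\Lambda=\nu^{-0.22}$. We linearize around $V=V^s$ and
\[
U=U^s+Jr^a,\qquad\text{leaving}\qquad r^\sharp:=\bar v_1-U=(1-J)r^a+r^b .
\]
Let $\cE=\sum_{k\ne0}\|e^{\epsilon\nu^{1/3}t}u_k\|_\cX$ on $(0,t_*)$. While the strong solution exists, $\cE$ is finite and continuous in $t_*$, since regularity in $x$ propagates. Assume that
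\begin{equation}\label{boot}
\cE\le\nu^{0.98},\qquad\|r\|_{L^\infty L^2}\le\rho:=\nu^{0.455}.
\end{equation}
This holds for small $t_*$. We improve both bounds, with $\eta$ and then $\nu$ small.

\smallskip
\textbf{Step 3.} The zero mode. The $L^2$ and $H^1$ energy estimates for $r$, with Lemma \ref{bil}, give
\begin{align*}
\|r\|_{L^\infty L^2}+\|\na r\|_{L^2_\tau L^2}&\ls\nu^{-1}\|\bar F_\perp\|_{L^1_tL^2}\lx\nu^{-\frac32}\cE^2\le\nu^{0.46},\\
\|r\|_{L^\infty H^1}&\ls\rho+\nu^{-\frac32}\|\bar F_\perp\|_{L^2_tL^2}\ls\nu^{0.04}.
\end{align*}
The first line improves the second bound in \eqref{boot}.

The source of $r^a$ is $O(\rho)$ in $L^\infty L^2$. Energy estimates and the heat semigroup give $\|(-\De)^{1-\eta}r^a\|\ls\rho$. The equation then gives $\|\pa_\tau Jr^a\|\ls\rho\Lambda^{2\eta}$. By Sobolev embedding,
\[
\|Jr^a\|_{C^{3,\theta}}+\|\pa_\tau Jr^a\|_{C^{1,\theta}}\ls\rho\Lambda^{2+\theta+2\eta}\le\nu^{0.01},\qquad\|\pa_\tau Jr^a\|_{L^\infty}+\|Jr^a\|_{C^1}\ls\nu^{0.2}.
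\]
So $(U,V^s)$ satisfies the hypotheses of Proposition \ref{st}. Next, $\|r\cdot\na r^a\|\le\|r\|_{L^4}\|\na r^a\|_{L^4}\ls\rho^{3/2}$. The drift $V^s+r$ is divergence free and bounded in $L^4$, so the energy estimates for $r^b$ give
\[
\|r^b\|_{L^\infty H^1}\ls\nu^{0.99}+\rho^{\frac32}+\nu^{-\frac12}\|\bar F_1\|_{L^2_tL^2}\ls\nu^{0.68}.
\]
Since $\|(1-J)r^a\|_{H^1}\ls\rho\Lambda^{2\eta-1}$, we conclude that $\|r^\sharp\|_{L^\infty H^1}\ls\nu^{0.67}$.

\smallskip
\textbf{Step 4.} The nonzero modes. The function $u$ solves the equation in \eqref{lin}, with initial value $v_{\ne}^{\rm in}$ and force
\[
F=-(u\cdot\na u)_{\ne}-\big[r^\sharp\pa_xu+(u\cdot\na r^\sharp)e_1\big]-\nu\big[r\cdot\na u+u\cdot\na(V^s+r)\big].
\]
Subtract $\zeta(t)v_{\ne}^{\rm in}$, where $\zeta(0)=1$ and $\zeta=0$ for $t\ge1$. We put the new terms that contain $\nu$ in $F^\sharp$, and the others in $F^\flat$. Their total contribution, and that of $\zeta v^{\rm in}_{\ne}$ to $\cE$, is at most $C\sum_k|k|\|v_k^{\rm in}\|_2\ls\|v_{\ne}^{\rm in}\|_{H^4}$.

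For the brackets we use, on $\Sigma$, the inequalities
\[
\|g_1g_2\|\ls\|g_1\|_{H^1}\|g_2\|^{1-\eta}\|g_2\|_{H^1}^\eta,\qquad\|g\|_{L^\infty}\ls\|g\|_{H^1}^{1-\eta}\|g\|^\eta_{H^2}.
\]
For a single mode with $\|u\|_\cX=1$, they give
\begin{gather*}
\big\|\big(kr^\sharp u,\ r^\sharp Tu_\tau,\ wNr^\sharp,\ \tg\,u\cdot\na r^\sharp\big)\big\|_{L^2L^2}\lx\nu^{-\frac16}\|r^\sharp\|_{L^\infty H^1},\\
\|(r\cdot\na u,\ u\cdot\na r)\|_{L^2L^2}\lx\nu^{-\frac12}\|r\|_{L^\infty H^1}.
\end{gather*}
The first line also controls $\|u\cdot\na r^\sharp\|_*$, because $u\cdot\na r^\sharp=wNr^\sharp+T(u_\tau r^\sharp)-r^\sharp Tu_\tau$. We now sum Proposition \ref{st} over $k$ and use Lemma \ref{bil}:
\[
\cE\lx\|v_{\ne}^{\rm in}\|_{H^4}+\big(\nu^{-\frac{11}{12}}\cE+\nu^{0.67-\frac23}+\nu^{0.04}+\nu^{\frac13}\big)\cE .
\]
Under \eqref{boot}, each term in the parentheses is at most a fixed positive power of $\nu$. Hence $\cE\lx\|v_{\ne}^{\rm in}\|_{H^4}$, which improves the first bound in \eqref{boot}.

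It follows that $\|v\|_{H^1}$ stays bounded, so the solution is global. The stated estimates follow when $\eta$ is small in terms of $\sigma$. To replace $\na U$ by $\na U^s$ we use $\|Jr^a\|_{C^1}\ls\nu^{0.2}$ and $\|e^{\epsilon\nu^{1/3}t}u\|_{L^2L^2}\ls\nu^{-1/6}\cE$. Finally, $\bar F\in L^2_tL^2$, so the energy estimates for $\bar v_\perp$ and then for $\bar v_1-y$ show that both tend to zero in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $V^{\rm in}=0$, so that $U$ solves the one-dimensional heat equation. As in \cite{LSZ}, the maximum principle preserves the condition $\pa_yU>0$ and the strict sign of $\pa_y^2U$ in $(0,1)$. Every $U(\tau)$ is stable by Lemma \ref{planar}, and Theorem \ref{main} applies.
\end{proof}

\appendix
\section{Auxiliary estimates}

\begin{lemma}\label{planar}
Let $U(y)$ be smooth on $[0,1]$, with wall values $0,1$ and $U'>0$. If $U''$ has no zero in $(0,1)$ or vanishes identically, then $U$ is stable.
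\end{lemma}
\begin{proof}
Let $q$ be a Fourier coefficient in $z$ of a Rayleigh mode, and put $\al^2=k^2+l^2$. Let $\psi=q'/(U-c)=(q''-\al^2q)/(2U')\in L^2$. Then $\psi(0)=\psi(1)=0$,
\[
\al^2q=(U-c)\psi'-U'\psi,\qquad(U-c)(\psi''-\al^2\psi)=U''\psi .
\]
If $\im c>0$, Rayleigh's inflection point argument gives $\psi=0$. Now let $c=U(y_c)$. On each side of $y_c$, the Frobenius expansion shows that $\psi$ has a limit and that $\psi'$ is at most logarithmic. As $q$ is continuous, so is $\psi$. Thus $\psi\in H_0^1$, and $\psi''-\al^2\psi-U''\psi/(U-c-i0)$ is a multiple of $\delta_{y_c}$. Condition \eqref{out} makes this multiple zero, so $\psi$ is an embedded eigenfunction unless it vanishes.

If $U''\equiv0$, then $\psi=0$. Otherwise, pairing with $\bar\psi$ and taking the imaginary part gives $\psi(y_c)=0$. On each side of $y_c$ we may then write $\psi=(U-c)g$ with $g$ smooth, and $\int(U-c)^2(|g'|^2+\al^2|g|^2)=0$. So $\psi=0$ and $q=0$.
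\end{proof}

We use the following result of Romanov \cite[Lemma 2]{Rom}, in the form recorded in \cite[Lemma A.3]{BH}. There are $\delta_2,a_*>0$ such that, in the half-plane $\im\zeta\le\delta_2$, the function $A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\operatorname{Ai}$ has no zero and satisfies $\re(A_0'/A_0)\le-a_*$.

\begin{lemma}\label{Airy}
Let $\mu$ lie in a compact subset of $(0,\infty)$, and let $\re\la\ge-\epsilon_0$ with $\epsilon_0$ small. Let $B$ be the decaying solution of $B''=(i\mu\xi+\la)B$ on $\R_+$ with $B(0)=1$. Then $\int_0^\infty e^{-a\xi}B\,d\xi\ne0$ for all $a\ge0$.
\end{lemma}
\begin{proof}
By scaling, take $\mu=1$. Then $B=A_0'(\xi-i\la)/A_0'(-i\la)$. The denominator is nonzero because the zeros of $\operatorname{Ai}$ are real and less than $-2$. After an integration by parts, the integral is a nonzero multiple of $1-a\int_0^\infty e^{-a\xi}A_0(\xi-i\la)/A_0(-i\la)\,d\xi$. This has modulus at least $1-a/(a+a_*)>0$.
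\end{proof}

\begin{lemma}\label{osc}
For $x\ge0$, the integral $I(x)=\int_0^\infty\sin(xt-t^{3/2})\,dt/t$ satisfies $-\pi/3\le I(x)\le3.12$.
\end{lemma}
\begin{proof}
We have $I(0)=-\pi/3$. For $X=x^3>0$, the substitution $t=x^2u^2$ gives $I=2\int_0^\infty\sin(Xu^2(1-u))\,du/u$.

\emph{Case 1: $X\ge30$.} We deform the contour for $e^{iXu^2(1-u)}/u$. A small arc at the origin contributes $\pi/2$ to $I$. Next follow $u=ve^{i\pi/4}$ for $0<v<\sqrt2/3$. There $|\im e^{iXu^2(1-u)}|\le Xv^3e^{-2Xv^2/3}/\sqrt2$, so this segment contributes at most $1.16X^{-1/2}$. Finally follow $u=\frac23+ve^{-i\pi/4}$ for $v\ge-\sqrt2/3$. There the exponential has modulus $e^{-Xv^2(1+v/\sqrt2)}$, while $|u|\ge\sqrt2/3$ for $v<0$ and $|u|\ge2/3$ for $v>0$. This line contributes at most $\frac32(\sqrt3+1)(\pi/X)^{1/2}\le7.27X^{-1/2}$. Hence $|I-\pi/2|\le8.43/\sqrt{30}<1.54$.

\emph{Case 2: $X\le30$.} Write $I=I_+-I_-$, where $I_+$ is the integral over $0<u<1$. With $\psi=Xu^2(u-1)$,
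\[
I_-=\int_0^\infty\omega\sin\psi\,d\psi,\qquad\omega=\frac2{3\psi+Xu^2}.
\]
The function $\frac2{3\psi}-\omega=\frac2{3\psi(3u-2)}$ decreases to zero, so $I_-\le\pi/3$. Also, $Xu^2$ is concave in $\psi$ and at most $X+2\psi$. Thus $\omega$ is convex, and
\[
I_-=\int_0^\infty(\psi-\sin\psi)\,\omega''d\psi\ge\int_1^\infty(\psi-1)\,\omega''d\psi=\omega(1)\ge\frac2{35}.
\]
It remains to show that $0\le I_+\le3.17$. Expanding the sine gives
\[
I_+(X)=2\sum_{n\ge0}(-1)^n\frac{(4n+1)!}{(6n+3)!}X^{2n+1}=\frac X3-\frac{X^3}{1512}+\frac{X^5}{1801800}-\cdots .
\]
For $X\le30$ the terms decrease in modulus from $n=1$ on. Nine terms give
\[
3.150<I_+(15)<3.151,\quad I_+(16)<3.146,\quad2.75<I_+(21)<2.76,\quad1.39<I_+(30)<1.40,
\]
and the differentiated series gives $0<I_+'(15)<0.01$. On $[0,21]$ the argument of the sine lies in $[0,\pi]$, so $I_+$ is nonnegative and concave. Its maximum there is attained in $[15,16]$ and is less than $3.161$. On $[21,30]$ we use $|I_+''|\le2\int_0^1u^3(1-u)^2du=1/30$. This shows that $I_+$ is within $81/240$ of its chord, so $1<I_+<3.1$.
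\end{proof}

\begin{lemma}\label{nowall}
Let $\mu\in C^1(\T)$ be positive, $k\ne0$ and $\re\la\ge0$. Then \eqref{SWeq} has no nonzero solution $q_0\in H^2(\T)$.
\end{lemma}
\begin{proof}
Let $\Pi=\exp\int_1^{\mu(z)}\mathsf F(\tilde\mu,\la)\,d\tilde\mu/\tilde\mu$. Then $(q_0'/\Pi)'=k^2q_0/\Pi$, and so $\int_\T(|q_0'|^2+k^2|q_0|^2)/\Pi=0$. It suffices to show that the values of $\Pi$ lie in a sector of opening less than $\pi$. Put $\Lambda_0=3.12+\pi/3$. We prove that
\begin{equation}\label{sector}
\Big|\im\int_{\mu_1}^{\mu_2}\mathsf F(\mu,\la)\frac{d\mu}\mu\Big|\le\frac34\Lambda_0<\pi\qquad\text{for all }\mu_1,\mu_2>0 .
\end{equation}
By continuity we may assume that $\re\la>0$.

The function $B(|x|)/(4\pi|x|)$ is the Green function of $-\De+i\mu|x|+\la$ on $\R^3$ with pole at the origin. Let $\mathcal A>0$ be the integral over $0\le t\le1$ of the modulus of a Brownian motion in $\R^3$ with generator $\De$, started at the origin. The Feynman--Kac formula and Brownian scaling give
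\[
\int_0^\infty\xi B\,d\xi=\mathbb E\int_0^\infty e^{-\la t-i\mu\mathcal At^{3/2}}dt .
\]
Define $L(\zeta)=\int_0^\infty(1-e^{-\zeta t})e^{-it^{3/2}}dt/t$ for $\re\zeta\ge0$, and put $\zeta_\mu=\la(\mu\mathcal A)^{-2/3}$. Then $\la\int\xi B=\mathbb E[\zeta_\mu L'(\zeta_\mu)]$, and therefore
\[
\im\int_{\mu_1}^{\mu_2}\mathsf F\,\frac{d\mu}\mu=\frac34\,\mathbb E\big[\im L(\zeta_{\mu_2})-\im L(\zeta_{\mu_1})\big].
\]
Both points lie on the ray through $\la$. So it suffices to show that $\im L$ varies by at most $\Lambda_0$ on each ray in $\re\zeta>0$.

Rotating $t$ by $e^{-i\pi/3}$ shows that $L$ is entire, and real on $\arg\zeta=\pi/3$. Integration by parts over $t\ge(2+|\zeta|)^2$ gives $|L(\zeta)|\ls\log(2+|\zeta|)$ for $\re\zeta\ge0$. On the ray $\zeta=-ix$, Lemma \ref{osc} gives $\im L=-\pi/3-I(x)\in[-\Lambda_0,0]$. By the Phragm\'en--Lindel\"of principle, $\im L\in[-\Lambda_0,0]$ for $-\pi/2\le\arg\zeta\le\pi/3$. By reflection, $\im L\in[0,\Lambda_0]$ for $\pi/3\le\arg\zeta\le\pi/2$. This proves \eqref{sector}.
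\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} Y. Almog and B. Helffer, \emph{On the stability of laminar flows between plates}, Arch. Ration. Mech. Anal. 241 (2021).
\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, \emph{On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017).
\bibitem{BGM1} J. Bedrossian, P. Germain and N. Masmoudi, \emph{Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case}, Mem. Amer. Math. Soc. 266 (2020).
\bibitem{BGM2} J. Bedrossian, P. Germain and N. Masmoudi, \emph{Dynamics near the subcritical transition of the 3D Couette flow II: Above threshold case}, Mem. Amer. Math. Soc. 279 (2022).
\bibitem{BH} J. Bedrossian and S. He, \emph{Inviscid damping and enhanced dissipation of the boundary layer for 2D Navier--Stokes linearized around Couette flow in a channel}, Comm. Math. Phys. 379 (2020); arXiv:1909.07230.
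\bibitem{BGIY} D. Bian, E. Grenier, G. Iooss and Z. Yang, \emph{On the turbulence threshold for plane Couette flow and pipe Poiseuille flow}, arXiv:2612.46018.
\bibitem{Cha} S. J. Chapman, \emph{Subcritical transition in channel flows}, J. Fluid Mech. 451 (2002).
\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, \emph{Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020).
\bibitem{CWZ2} Q. Chen, D. Wei and Z. Zhang, \emph{Linear inviscid damping and enhanced dissipation for monotone shear flows}, Comm. Math. Phys. 400 (2023).
\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, \emph{Transition threshold for the 3D Couette flow in a finite channel}, Mem. Amer. Math. Soc. 296 (2024), no. 1478.
\bibitem{HH} P. Hall and N. J. Horseman, \emph{The linear inviscid secondary instability of longitudinal vortex structures in boundary layers}, J. Fluid Mech. 232 (1991).
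\bibitem{HS} P. Hall and F. T. Smith, \emph{On strongly nonlinear vortex/wave interactions in boundary-layer transition}, J. Fluid Mech. 227 (1991).
\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang, \emph{Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition}, arXiv:2603.01797.
\bibitem{RSBH} S. C. Reddy, P. J. Schmid, J. S. Baggett and D. S. Henningson, \emph{On stability of streamwise streaks and transition thresholds in plane channel flows}, J. Fluid Mech. 365 (1998).
\bibitem{Rom} V. A. Romanov, \emph{Stability of plane-parallel Couette flow}, Funct. Anal. Appl. 7 (1973).
\bibitem{SW} F. T. Smith and A. G. Walton, \emph{Nonlinear interaction of near-planar TS waves and longitudinal vortices in boundary-layer transition}, Mathematika 36 (1989).
\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, \emph{Hydrodynamic stability without eigenvalues}, Science 261 (1993).
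\bibitem{Wal} F. Waleffe, \emph{On a self-sustaining process in shear flows}, Phys. Fluids 9 (1997).
\bibitem{WZ} D. Wei and Z. Zhang, \emph{Transition threshold for the 3D Couette flow in Sobolev space}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019).
\end{thebibliography}
\end{document}
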